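\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\rank}{\mathrm{rank}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\size}{\mathrm{size}}
\newcommand{\VF}{\mathsf{VF}}
\newcommand{\VNP}{\mathsf{VNP}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{la}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainrest}{Theorem \ref{thm:main} \normalfont(restated)}
\newtheorem*{sharprest}{Theorem \ref{thm:sharp} \normalfont(restated)}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}

\title{Rank Methods Prove at Most Quadratic Lower Bounds\\ for Low-Degree Formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}

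\begin{document}
\maketitle

\begin{abstract}
A \emph{rank method} maps polynomials linearly to matrices and certifies hardness by large rank.
Efremenko, Garg, Oliveira and Wigderson~\cite{EGOW} showed that such methods cannot prove tensor rank lower bounds above $2^d n^{\lfloor d/2\rfloor}$, leaving open their power against stronger models.
In this paper, we determine that power for \emph{arithmetic formulas} of low degree and unrestricted depth, in characteristic zero.
For every rank method on $n$-variate polynomials of degree $d$, with matrices of any size, we show that some formula of size $n^2(d\log n)^{O(d)}$ attains a third of the largest possible rank.
Rank methods therefore cannot prove a superpolynomial formula lower bound in degree $O(\frac{\log n}{\log\log n})$, nor a bound $n^{2+\Omega(1)}$ in degree $o(\frac{\log n}{\log\log n})$.
The same holds for set-multilinear formulas, where the exponent $2$ is optimal.
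\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

Algebraic complexity theory asks how many arithmetic operations are needed to compute a given polynomial. In Valiant's framework~\cite{Valiant}, the class $\VF$ contains the polynomial families with small formulas, and $\VNP$ plays the role of the explicit families.

Most classical lower bounds for restricted formulas and circuits follow one plan. One attaches a matrix to each polynomial, linearly in its coefficients, and shows that small computations give matrices of small rank. The partial derivative method~\cite{NW}, its shifted version~\cite{Kayal}, the lower bounds for multilinear formulas~\cite{Raz09} and those for constant-depth circuits~\cite{LST21} all have this form. Since the matrix may be chosen freely, the failure of particular choices says little about the plan itself.

\subsection{Rank methods and tensor rank}

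A \emph{rank method} is a linear map $L$ from a space of polynomials to a space of matrices. There is no restriction on the size of the matrices or on the complexity of $L$. We write
\[
  R(L) := \max_f\ \rank\, L(f).
\]
For tensor rank, the limits of all such maps are known.

\begin{thm}[\cite{EGOW}]\label{thm:EGOW}
Let $L$ be a rank method on tensors $[n]^d\to\F$, where $\F$ has characteristic zero. If $L$ has rank at most $r$ on every tensor of rank one, then $R(L)\le 2^d n^{\lfloor d/2\rfloor}r$.
\end{thm}

The exponent in Theorem~\ref{thm:EGOW} grows with $d$. It therefore leaves ample room for a rank method to prove superpolynomial formula lower bounds in any unbounded degree.

\subsection{Rank methods and low-degree formulas}

Low degree is the natural place to look for such a method. Raz~\cite{Raz13} showed that formulas of degree $d=O(\frac{\log n}{\log\log n})$ can be made set-multilinear at polynomial cost. In this range, a superpolynomial lower bound for set-multilinear formulas separates $\VF$ from $\VNP$. Limaye, Srinivasan and Tavenas~\cite{LST21} carried out the constant-depth analogue of this program with a rank method.

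Our main result says that no rank method can complete the program at unrestricted depth. In fact, rank methods stop at the quadratic bounds that have long been known by other means~\cite{Kalorkoti}.

\begin{thm}[informal]
In characteristic zero, no rank method proves a superpolynomial formula lower bound in degree $O(\frac{\log n}{\log\log n})$. In degree $o(\frac{\log n}{\log\log n})$, none proves a lower bound above $n^{2+o(1)}$.
\end{thm}

\subsection{Formulas of nearly maximal rank}

The size of a formula is its number of leaves. Let $\mathcal T_{n,d}$ be the space of set-multilinear polynomials in $d$ blocks of $n$ variables.

\begin{thm}[Main theorem]\label{thm:main}
Let $n\ge2$ and $d\ge1$. For every rank method $L$ on $\mathcal T_{n,d}$ over a field of characteristic zero, there is a set-multilinear formula of size at most $n^2(8d\log n)^{6d}$ computing a polynomial $g$ with
\[
  \rank\,L(g)\ \ge\ R(L)/3 .
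\]
\end{thm}

The statement passes to general polynomials and general formulas.

\begin{cor}\label{cor:general}
For every rank method $L$ on the polynomials of degree at most $d$ in $n$ variables, over a field of characteristic zero, some formula of size at most $(n+1)^2(8d\log(n+1))^{6d}$ computes a polynomial $g$ of degree at most $d$ with $\rank\,L(g)\ge R(L)/3$.
\end{cor}

\begin{proof}
Substitute $x_1,\dots,x_n,1$ for the variables of each block. This maps $\mathcal T_{n+1,d}$ linearly onto the polynomials of degree at most $d$, and it preserves formula size. Apply Theorem~\ref{thm:main} to the composition of $L$ with this map.
\end{proof}

To see that these are barriers, let $s_0$ be the size bound above. A rank argument usually proves an inequality $\rank\,L(g)\le a\cdot\size(g)$ for all formulas, and concludes that $\size(f)\ge \rank\,L(f)/a$. By the theorem, this ratio never exceeds $3s_0$. More generally, for $s\ge s_0$, no polynomial has rank more than three times the largest rank attained in size $s$.

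The exponent $2$ in Theorem~\ref{thm:main} cannot be lowered.

\begin{thm}\label{thm:sharp}
Let $p,q\ge2$ be integers, $n=p^q$ and $d=2q-1$. Over any field there is a nonzero rank method $L$ on $\mathcal T_{n,d}$ such that every set-multilinear formula of size $s$ computes a polynomial $g$ with
\[
  \rank\,L(g)\ \le\ s\cdot R(L)/n^{2-2/q}.
\]
\end{thm}

So the supremum of the exponents that rank methods can prove against set-multilinear formulas of bounded degree is exactly $2$. We also prove a cubic bound in which one formula serves any finite family of rank methods at once (Theorem~\ref{thm:cubic}). This covers arguments that choose a partition or restriction at random, or that choose it from a finite family after seeing the formula.

We do not treat positive characteristic, or arguments in which the rank of the hard polynomial exceeds that of small formulas only slightly. Some restriction on the degree is necessary in Theorem~\ref{thm:main}: in high degree, rank methods do prove superpolynomial lower bounds for set-multilinear formulas~\cite{KS,TLS}.

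\subsection{Related work}

Theorem~\ref{thm:EGOW} was extended by Garg, Makam, Oliveira and Wigderson~\cite{GMOW}, and it has a geometric counterpart in the cactus barrier~\cite{Galazka}. These results apply to all rank methods, but they concern sums of rank-one tensors or of powers of linear forms. To our knowledge, no barrier with an exponent independent of $d$ has been published for formulas.

The closest earlier work is that of Limaye, Srinivasan and Tavenas~\cite{LST22}. They study a single family of rank methods, the partial derivative method with blocks of unequal sizes. They characterize its strength by a combinatorial quantity called tree bias, and derive limitations in bounded depth. Our cost of a tree (Definition~\ref{df:cost}) is a variant of their quantity, and Theorem~\ref{thm:sharp} is an instance of their method. The new step is to show that an \emph{arbitrary} rank method is controlled by one list of such weights.

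For that step we bound all $2^d$ partial transposes of a matrix simultaneously. Partial transposes were used for formula lower bounds by Rossman and Zhu~\cite{RZ}, whose terminology we follow. We borrow several other standard tools:
\begin{itemize}
\item operator scaling~\cite{Gurvits,KN};
\item the canonical form of a matrix product state~\cite{PVWC};
\item the expansion of a fourth moment into flattenings, as in~\cite{HP,HNQ};
\item Cartesian trees~\cite{Vuillemin};
\item greedy augmentation in matrix spaces, as in~\cite{BJP}.
\end{itemize}

Superpolynomial lower bounds for general arithmetic circuits were announced by Anthropic and by OpenAI in November 2026; see the account in~\cite{Raz26}. That account describes a technique based on Strassen's spectral points, and reports a superpolynomial bound in degree $(\log n)^c$ for a small constant $c$. Corollary~\ref{cor:general} shows that, in characteristic zero, no rank method can reproduce such a bound, even for formulas. Our proofs do not use these results.

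\subsection{Outline of the paper}

In \S\ref{sec:prelims} we fix notation and reduce the problem to attaining a small fraction of $R(L)$. In \S\ref{sec:PT} we show that every rank method correlates with one whose partial transposes all have controlled norm. In \S\ref{sec:cubic} we use random formulas to obtain the cubic bound. In \S\ref{sec:main} we refine the choice of formula and prove the main theorem. In \S\ref{sec:sharp} we prove that its exponent is optimal.

\section{Preliminaries}\label{sec:prelims}

We write $[n]=\{1,\dots,n\}$, and logarithms are to base $2$. Throughout, $n\ge2$ and $d\ge1$. We put
\[
  \Lambda:=8d\log n,\qquad K:=\lfloor\Lambda^{5d}\rfloor .
\]
Note that $\Lambda\ge8$ and $d2^d\le\Lambda^d$.

\subsection{The underlying field}

It suffices to prove Theorems~\ref{thm:main} and~\ref{thm:cubic} over $\C$. The coefficients of finitely many rank methods generate a finitely generated field, which embeds in $\C$. The number $R(L)$ is the rank of a symbolic matrix, so it does not change under this embedding.

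Given a complex formula, regard its scalar coefficients as indeterminates. A minor that was nonzero becomes a nonzero polynomial in them. Finitely many such polynomials have a common rational non-root, which gives a formula over $\mathbb Q$ of the same size. We therefore work over $\C$ until \S\ref{sec:sharp}.

\subsection{Matrices and tensors}

We identify a polynomial in $\mathcal T_{n,d}$ with its coefficient tensor $T=(T_x)_{x\in[n]^d}$. A rank method is then a family of matrices $L=(L_x)_{x\in[n]^d}$, with
\[
  L(T)=\sum_x T_xL_x .
\]
For two such families of the same format, let $\langle L,M\rangle:=\sum_x\tr(L_x^*M_x)$ and $|L|^2:=\langle L,L\rangle$.

For a matrix $A$, we write $\|A\|$ for the operator norm and $\|A\|_p$ for the $\ell_p$ norm of the singular values. H\"older's inequality gives
\begin{equation}\label{eq:holder}
  |\tr(A^*B)|\ \le\ \|A\|_{4/3}\,\|B\|_4\ \le\ \rank(A)^{1/4}\,\|A\|_2\,\|B\|_4 .
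\end{equation}

\subsection{Set-multilinear formula size}

\begin{df}
A variable of block $c$ is a \emph{set-multilinear formula} with scope $\{c\}$. A linear combination of formulas with the same scope is a formula with that scope. A product of two formulas with disjoint scopes is a formula whose scope is their union. The \emph{size} of a formula is its number of variable occurrences.
\end{df}

\subsection{Amplifying rank}

\begin{la}\label{la:amplify}
Let $\mathcal C\subseteq\mathcal T_{n,d}$ be closed under scalar multiples. Suppose that for every rank method $L$ there is $T\in\mathcal C$ with $\rank\,L(T)\ge R(L)/K$. Then for every $L$, some sum $g$ of at most $K$ members of $\mathcal C$ satisfies $\rank\,L(g)\ge R(L)/3$.
\end{la}

\begin{proof}
Start from $g=0$, and suppose that $r:=\rank\,L(g)<R(L)/3$. Let $L'(T)$ be the map that $L(T)$ induces from the kernel of $L(g)$ to its cokernel. Then $L'$ is a rank method, and
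\[
  R(L')\ge R(L)-2r>R(L)/3 .
\]
Choose $T\in\mathcal C$ with $\rank\,L'(T)\ge R(L)/(3K)$.

In suitable bases, $L(g)=\left(\begin{smallmatrix}I_r&0\\0&0\end{smallmatrix}\right)$, and $L'(T)$ is the lower right block of $L(T)$. Divide the lower rows of $L(g+\varepsilon T)$ by $\varepsilon$ and let $\varepsilon\to0$. The limit is block triangular, with diagonal blocks $I_r$ and $L'(T)$. Hence
\[
  \rank\,L(g+\varepsilon T)\ge r+R(L)/(3K)
\]
for small $\varepsilon\ne0$. After at most $K$ such steps, the rank reaches $R(L)/3$.
\end{proof}

\section{Partial transposes of a rank method}\label{sec:PT}

This section attaches $d$ real weights to an arbitrary rank method. For the partial derivative method, these weights would be the signed logarithms of the block sizes.

\subsection{Balanced rank methods}

\begin{df}
A family $L=(L_x)$ of $\rho\times\rho$ matrices is \emph{balanced} if
\[
  \sum_xL_xL_x^*=\sum_xL_x^*L_x=I_\rho .
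\]
\end{df}

\begin{la}\label{la:balance}
For every rank method $L$ with $\rho:=R(L)\ge1$, there is a balanced family $L'$ of $\rho\times\rho$ matrices such that $\rank\,L'(T)\le\rank\,L(T)$ for all $T$.
\end{la}

\begin{proof}
Keep only $\rho$ rows and $\rho$ columns on which some $L(T_0)$ is invertible. Let $\mathcal O$ be the closure of the set of families $(UL_xV)_x$ with $\det U=\det V=1$. Every $L'\in\mathcal O$ satisfies the rank inequality, because rank does not increase in a limit. It also satisfies $\det L'(T_0)=\det L(T_0)\ne0$, so it is nonzero.

Choose $L'\in\mathcal O$ minimizing $|L'|$. For a traceless Hermitian matrix $X$, the family $(e^{tX}L'_x)_x$ lies in $\mathcal O$. Differentiating its squared norm at $t=0$ gives $\tr(X\sum_xL'_xL_x'^*)=0$. So $\sum_xL'_xL_x'^*$ is a scalar matrix, and by the same argument so is $\sum_xL_x'^*L'_x$. The two have the same positive trace, so a rescaling of $L'$ is balanced.
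\end{proof}

\subsection{Norms of partial transposes}

\begin{df}
A \emph{pattern} on a set $v\subseteq[d]$ is an ordered partition $\pi=(I,J,Z)$ of $v$, with empty parts allowed. For a family $M=(M_x)$, a pattern $\pi$ on $[d]$ and $z\in[n]^Z$, define the matrix $M^{\pi,z}$ by
\[
  M^{\pi,z}\big((a,x_I),(x_J,b)\big):=M_x(a,b),\qquad\text{where } x_Z=z .
\]
\end{df}

When $Z=\emptyset$, these are the $2^d$ partial transposes of the block row $[M_x]_x$: the indices in $I$ have been moved from the columns to the rows. The set $Z$ allows us to fix some indices as well.

\begin{df}
Let $\alpha,\beta\in\mathbb R_{>0}^d$. A family $M$ is \emph{$(\alpha,\beta)$-factored} if
\[
  M_x=A_1(x_1)A_2(x_2)\cdots A_d(x_d)
\]
for rectangular matrices $A_c(i)$ satisfying
\[
  \Big\|\sum_{i\in[n]} A_c(i)A_c(i)^*\Big\|\le\alpha_c,\qquad
  \Big\|\sum_{i\in[n]} A_c(i)^*A_c(i)\Big\|\le\beta_c .
\]
The \emph{weight} of a pattern is
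\[
  \wt(I,J,Z):=\prod_{c\in I}\beta_c\ \prod_{c\in J}\alpha_c\ \prod_{c\in Z}\min\{\alpha_c,\beta_c\}.
\]
\end{df}

A factorization in one order controls every pattern.

\begin{la}\label{la:norms}
If $M$ is $(\alpha,\beta)$-factored, then $\|M^{\pi,z}\|^2\le\wt(\pi)$ for all $\pi$ and $z$.
\end{la}

\begin{proof}
The matrix $M^{\pi,z}$ is a product of $d$ operators, one for each $c$, each tensored with an identity on the other indices.
\begin{itemize}
\item For $c\in I$, the operator is the block column of the $A_c(i)$. Its squared norm is at most $\beta_c$.
\item For $c\in J$, it is the block row of the $A_c(i)$. Its squared norm is at most $\alpha_c$.
\item For $c\in Z$, it is $A_c(z_c)$, which is a submatrix of both.\qedhere
\end{itemize}
\end{proof}

\subsection{Every balanced method correlates with a factored one}

\begin{prop}\label{prop:test}
Let $L$ be a balanced family of $\rho\times\rho$ matrices. There is an $(\alpha,\beta)$-factored family $M$ such that
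\begin{enumerate}
\item[\textup{(a)}] $|M|^2\le\rho$ and $|\langle L,M\rangle|\ge\rho/(2\Lambda^{d-1})$;
\item[\textup{(b)}] $\prod_c\alpha_c=\prod_c\beta_c\le2^d$;
\item[\textup{(c)}] $1/n\le\alpha_c/\beta_c\le n$ for every $c$.
\end{enumerate}
\end{prop}

\begin{proof}
We first factor $L$ itself. For $0\le c\le d$, flatten $L$ into a matrix with rows $(a,x_1,\dots,x_c)$ and columns $(x_{c+1},\dots,x_d,b)$. Choose a matrix with orthonormal rows and the same row space, and write it as a block row $[B_c(y)]_{y\in[n]^{d-c}}$. It has at most $\rho n^c$ rows. Since $L$ is balanced, we may take $B_0(y)=L_y$ and $B_d=I_\rho$.

For each $i\in[n]$, the rows of $[B_{c-1}(i,y)]_y$ lie in the row space of $[B_c(y)]_y$. So there are matrices $A_c(i)$ with $B_{c-1}(i,y)=A_c(i)B_c(y)$ for all $y$. By orthonormality of the rows,
\begin{equation}\label{eq:canonical}
  L_x=A_1(x_1)\cdots A_d(x_d),\qquad \sum_iA_c(i)A_c(i)^*=I .
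\end{equation}
Define positive semidefinite matrices by
\[
  D_0:=I_\rho,\qquad D_c:=\sum_iA_c(i)^*D_{c-1}A_c(i).
\]
Then $D_d=\sum_xL_x^*L_x=I_\rho$. Also $\|D_c\|\le n^c$, since each $A_c(i)$ has norm at most $1$.

\medskip
Next we discard small eigenvalues. For $0<c<d$, let $Q_c$ be the spectral projection of $D_c$ onto the eigenvalues at most $\tau:=1/(4d^2n^d)$, and let $P_c:=I-Q_c$. Then
\[
  \tr(Q_cD_c)\le\tau\rho n^d=\rho/(4d^2).
\]
Suppressing the arguments $x_c$, put $L^\flat:=A_1P_1A_2\cdots P_{d-1}A_d$. We have
\[
  L-L^\flat=\sum_{c=1}^{d-1}(A_1\cdots A_c)\,Q_c\,H_c,
  \qquad H_c:=A_{c+1}P_{c+1}\cdots P_{d-1}A_d .
\]
By \eqref{eq:canonical}, $\sum_yH_c(y)H_c(y)^*\preceq I$. So the $c$th term has squared norm at most $\tr(Q_cD_c)$. It follows that $|L-L^\flat|\le\sqrt\rho/2$. Since $|L|^2=\rho$, we get $|\langle L,L^\flat\rangle|\ge\rho/2$.

\medskip
Now write $P_c=\sum_hP_{c,h}$, where $P_{c,h}$ keeps the eigenvalues of $D_c$ that exceed $\tau$ and lie in $(2^{h-1},2^h]$. The number of integers $h$ needed is at most
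\[
  \log(n^d/\tau)+2=2d\log n+2\log d+4\le\Lambda .
\]
This expands $L^\flat$ into at most $\Lambda^{d-1}$ terms. One of them, $M$, satisfies $|\langle L,M\rangle|\ge\rho/(2\Lambda^{d-1})$. Let $h_1,\dots,h_{d-1}$ be its indices. Put $h_0=h_d=0$ and $P_{0,0}=P_{d,0}=I_\rho$. The factors of $M$ are
\[
  \tilde A_c(i):=P_{c-1,h_{c-1}}\,A_c(i)\,P_{c,h_c}.
\]
By \eqref{eq:canonical}, $\sum_i\tilde A_c(i)\tilde A_c(i)^*\preceq I$. This gives $|M|^2\le\rho$ and proves (a).

Since $P_{c-1,h_{c-1}}\preceq2^{1-h_{c-1}}D_{c-1}$, we also have
\[
  \sum_i\tilde A_c(i)^*\tilde A_c(i)
  \ \preceq\ 2^{1-h_{c-1}}\,P_{c,h_c}D_cP_{c,h_c}
  \ \preceq\ 2^{1+h_c-h_{c-1}}I .
\]
Let $\alpha_c$ and $\beta_c$ be the exact norms of these two sums. They are positive because $M\ne0$. We have $\prod_c\alpha_c\le1$, and $\prod_c\beta_c\le2^d$ by telescoping. Both $\alpha_c$ and $\beta_c$ lie between $\max_i\|\tilde A_c(i)\|^2$ and $n$ times this number, so (c) holds.

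It remains to equalize the two products. If $\prod\alpha_c<\prod\beta_c$, continuously raise those $\alpha_c$ that are below $\beta_c$, never beyond $\beta_c$, until the products agree. The other case is symmetric. The family $M$ is still $(\alpha,\beta)$-factored, (c) is preserved, and (b) now holds.
\end{proof}

\section{A cubic bound from random formulas}\label{sec:cubic}

Before the main theorem, we prove a version with exponent $3$. Its advantage is that a single formula works for many rank methods.

\begin{thm}\label{thm:cubic}
For every finite family of rank methods on $\mathcal T_{n,d}$ over a field of characteristic zero, there is a set-multilinear formula of size at most $n^3\Lambda^{8d}$ computing a polynomial $g$ with $\rank\,L(g)\ge R(L)/3$ for every $L$ in the family.
\end{thm}

\subsection{Random formulas and their fourth moments}

A \emph{tree} is a rooted binary tree whose leaves are labelled bijectively by $[d]$. We identify each node with the set of leaves below it. A \emph{weight vector} is a vector $w\in[-\log n,\log n]^d$ whose entries sum to zero. We write $w(v):=\sum_{c\in v}w_c$.

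\begin{df}\label{df:cost}
Fix a weight vector and a tree. For an internal node $v$ with children $v',v''$, and for a leaf $\{c\}$, put
\[
  e(v):=\tfrac12\big(|w(v')|+|w(v'')|-|w(v)|\big),\qquad
  e(\{c\}):=\log n-|w_c| .
\]
These numbers are nonnegative. The \emph{cost} of the tree is $\max_{c\in[d]}\sum_{v\ni c}e(v)$.
\end{df}

\begin{df}
The \emph{random formula} of a weight vector and a tree is defined from the leaves upward. At each node $v$, let $m_v:=\lceil2^{e(v)}\rceil$ and
\[
  T^v:=\frac1{\sqrt{m_v}}\sum_{j=1}^{m_v}\zeta_jU_j .
\]
The $\zeta_j$ are uniform in $\{\pm1,\pm\sqrt{-1}\}$, the $U_j$ are copies of a random polynomial $U^v$, and all of these are independent. At a leaf $\{c\}$, the polynomial $U^v$ is $\sqrt n$ times a uniformly random variable of block $c$. At an internal node, it is the product of independent copies of $T^{v'}$ and $T^{v''}$. We write $T$ for the polynomial at the root.
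\end{df}

Each leaf lies in at most $d$ nodes, and $m_v\le2\cdot2^{e(v)}$. So every outcome has size
\begin{equation}\label{eq:size}
  \sum_{c\in[d]}\ \prod_{v\ni c}m_v\ \le\ d\,2^d\cdot2^{\mathrm{cost}} .
\end{equation}

\begin{la}\label{la:moment}
Let $M$ be $(\alpha,\beta)$-factored, with $|M|^2\le\rho$, and suppose that $\alpha,\beta$ satisfy \textup{(b)} and \textup{(c)} of Proposition~\ref{prop:test}. Put $w_c:=\log(\alpha_c/\beta_c)$. For every tree, the random formula satisfies
\[
  \E[T_x\overline{T_y}]=\mathbf 1[x=y],\qquad \E\,\|M(T)\|_4^4\le8^d\rho .
\]
\end{la}

\begin{proof}
By (b) and (c), $w$ is a weight vector. The first claim holds for every $U^v$ and $T^v$, by induction from the leaves.

For a pattern $\pi=(I,J,Z)$ on $v$, let $\Delta_\pi(x,y,x',y')$ be the indicator of the conditions
\[
  x=y',\ x'=y\ \text{ on } I;\qquad
  x=y,\ x'=y'\ \text{ on } J;\qquad
  x=y=x'=y'\ \text{ on } Z .
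\]
Let $\alpha(v):=\prod_{c\in v}\alpha_c$, define $\beta(v)$ likewise, and put
\[
  \gamma(v):=\max\{\alpha(v),\beta(v)\}=\sqrt{\alpha(v)\beta(v)}\cdot2^{|w(v)|/2}.
\]
We claim that there are coefficients $a_v(\pi)\ge0$ with
\begin{equation}\label{eq:claim}
  \E\big[T^v_x\overline{T^v_y}T^v_{x'}\overline{T^v_{y'}}\big]=\sum_\pi a_v(\pi)\Delta_\pi,
  \qquad
  \sum_\pi a_v(\pi)\,\wt(\pi)\le(4^{|v|}-1)\,\gamma(v).
\end{equation}
Averaging over the phases $\zeta_j$ shows that the fourth moment in \eqref{eq:claim} equals
\[
  \Big(1-\frac1{m_v}\Big)\big(\Delta_{(v,\emptyset,\emptyset)}+\Delta_{(\emptyset,v,\emptyset)}\big)
  +\frac1{m_v}\,\E\big[U^v_x\overline{U^v_y}U^v_{x'}\overline{U^v_{y'}}\big].
\]
The first part has total weight at most $\alpha(v)+\beta(v)\le2\gamma(v)$.

At a leaf $v=\{c\}$, the last expectation is $n\Delta_{(\emptyset,\emptyset,v)}$. Since $n/m_v\le2^{|w_c|}$, the second part has weight at most $2^{|w_c|}\min\{\alpha_c,\beta_c\}=\gamma(v)$. The total is at most $3\gamma(v)$, as required.

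At an internal node, the last expectation is the product of the fourth moments of the two children. Patterns on $v'$ and $v''$ combine to a pattern on $v$, and their weights multiply. Moreover,
\[
  \gamma(v')\gamma(v'')=2^{e(v)}\gamma(v)\le m_v\gamma(v).
\]
So the total weight is at most
\[
  \big(2+(4^{|v'|}-1)(4^{|v''|}-1)\big)\gamma(v)\le(4^{|v|}-1)\gamma(v).
\]
This proves \eqref{eq:claim}.

For a pattern $\pi$ on $[d]$, expanding the Schatten norm and using Lemma~\ref{la:norms} gives
\[
  \sum_{x,y,x',y'}\Delta_\pi\cdot\tr(M_xM_y^*M_{x'}M_{y'}^*)
  =\sum_z\|M^{\pi,z}\|_4^4
  \le\wt(\pi)\sum_z\|M^{\pi,z}\|_2^2
  \le\wt(\pi)\,\rho .
\]
Now apply \eqref{eq:claim} at the root, where $\gamma([d])\le2^d$.
\end{proof}

The next proposition is the heart of the argument. All that remains of the rank method afterwards is a list of $d$ numbers.

\begin{prop}\label{prop:weights}
For every rank method $L$ there is a weight vector $w$ with the following property. For every tree, some outcome $T$ of the random formula satisfies $\rank\,L(T)\ge R(L)/K$.
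\end{prop}

\begin{proof}
We may assume $\rho:=R(L)\ge1$. By Lemma~\ref{la:balance}, we may assume that $L$ is a balanced family of $\rho\times\rho$ matrices. Take $M$ from Proposition~\ref{prop:test} and $w$ from Lemma~\ref{la:moment}. Fix a tree, and let $r$ be the largest rank of $L(T)$ over all outcomes.

The second moments of $T$ give
\[
  \E\,\tr(L(T)^*M(T))=\langle L,M\rangle,\qquad \E\,\|L(T)\|_2^2=\rho .
\]
By \eqref{eq:holder}, the Cauchy--Schwarz inequality and Lemma~\ref{la:moment},
\[
  \frac{\rho}{2\Lambda^{d-1}}
  \ \le\ r^{1/4}\,\E\big[\|L(T)\|_2\,\|M(T)\|_4\big]
  \ \le\ r^{1/4}\,\rho^{1/2}\,(8^d\rho)^{1/4}.
\]
Hence $\rho/r\le16\cdot8^d\Lambda^{4d-4}$. Since $\Lambda\ge8$, this is at most $\Lambda^{5d}/256\le K$.
\end{proof}

\subsection{Trees from nonnegative walks}

Given an ordering $c_1,\dots,c_d$ of $[d]$, let $S_j:=w_{c_1}+\dots+w_{c_j}$. Thus $S_0=S_d=0$.

\begin{la}\label{la:cartesian}
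If every $S_j$ is nonnegative, then there is a tree such that, for every $j\in[d]$,
\[
  \sum_{\textup{internal } v\ni c_j}e(v)=\max\{S_{j-1},S_j\}.
\]
\end{la}

\begin{proof}
Each node will be an interval $v=\{c_{a+1},\dots,c_b\}$. Put $t(v):=\max\{S_a,S_b\}$. We maintain the property that $S_i\ge t(v)$ whenever $a<i<b$. It holds at the root, where $t=0$.

Split a node with $b-a\ge2$ at an index $i$ with $a<i<b$ that minimizes $S_i$. Both children have $t=S_i$, so they inherit the property. Furthermore,
\[
  e(v)=\tfrac12\big((S_i-S_a)+(S_i-S_b)-|S_a-S_b|\big)=S_i-t(v).
\]
So $e(v)$ is the increase in $t$ from $v$ to either child. The sum along the path to $c_j$ telescopes to $t(\{c_j\})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cubic}]
A \emph{shape} is a tree with an integer $k_v\ge0$ at each internal node, such that the $k_v$ sum to at most $2\log n+d$ along every path from the root. There are at most $(2d)^d\le\Lambda^d$ trees, so there are at most $\Lambda^{2d}$ shapes.

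The \emph{generic formula} of a shape has a linear form with $n$ indeterminate coefficients at each leaf. At an internal node $v$, it is a sum of $2^{k_v}$ products, each using fresh copies of the formulas of the two children. Its size is at most $d2^dn^3\le\Lambda^dn^3$. Let $\mathcal C$ be the set of all specializations of these formulas.

Every weight vector has an ordering with $0\le S_j\le2\log n$ for all $j$. Indeed, take a nonnegative weight if the current sum is below $\log n$ and such a weight remains, and take a negative weight otherwise. For the tree of Lemma~\ref{la:cartesian}, the integers $k_v:=\lceil e(v)\rceil$ form a shape. As $m_v\le2^{k_v}$, every outcome of the random formula lies in $\mathcal C$. By Proposition~\ref{prop:weights}, $\mathcal C$ satisfies the hypothesis of Lemma~\ref{la:amplify}.

Let $\Phi$ be the sum of $K$ fresh copies of the generic formula of every shape. It has size at most $n^3\Lambda^{8d}$. By Lemma~\ref{la:amplify}, for each $L$ some specialization of $\Phi$ has rank at least $R(L)/3$. This is a nonempty Zariski-open condition on the coefficients, so finitely many such conditions hold simultaneously.
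\end{proof}

\section{The quadratic bound}\label{sec:main}

We now remove a factor $n$ and prove the main theorem.

\begin{mainrest}
For every rank method $L$ on $\mathcal T_{n,d}$ over a field of characteristic zero, some set-multilinear formula of size at most $n^2\Lambda^{6d}$ computes a polynomial $g$ with $\rank\,L(g)\ge R(L)/3$.
\end{mainrest}

In \S\ref{sec:cubic}, every linear form was charged for $n$ variables. The random formula uses only about $n2^{-|w_c|}$ of them in a form of block $c$. We exploit this by letting the walk rise above $\log n$ only on steps that are long enough to pay for the excess.

\subsection{Ordering the weights}

\begin{la}\label{la:order}
Every weight vector has an ordering such that, for all $j\in[d]$,
\[
  S_j\ge0\qquad\text{and}\qquad\min\{S_{j-1},S_j\}\le\log n .
\]
\end{la}

\begin{proof}
List the zero weights first. After that, take a negative weight whenever one can be taken without making the sum negative, and otherwise take a positive weight. The rule never gets stuck: if only negative weights remain, they add up to minus the current sum, so any of them can be taken.

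Suppose a positive weight is taken when the sum is $S$. Some negative weight must remain, and every remaining negative weight has absolute value greater than $S$. Hence $S<\log n$.

Suppose a negative weight $w_c$ is taken. The most recent positive step began at some sum $S$. At that time $w_c$ was unused and could not be taken, so $S<|w_c|$. After that step the sum was at most $S+\log n$, and it has not increased since. So the present step ends at a sum of at most $S+\log n-|w_c|<\log n$.
\end{proof}

\begin{cor}\label{cor:cost}
Every weight vector has a tree of cost at most $2\log n$.
\end{cor}

\begin{proof}
Apply Lemma~\ref{la:cartesian} to the ordering of Lemma~\ref{la:order}. Including the leaf, the path to $c_j$ contributes
\[
  \max\{S_{j-1},S_j\}+\log n-|S_j-S_{j-1}|
  =\min\{S_{j-1},S_j\}+\log n\ \le\ 2\log n .\qedhere
\]
\end{proof}

\subsection{Small formulas of large rank}

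\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathcal C$ be the set of polynomials in $\mathcal T_{n,d}$ that have set-multilinear formulas of size at most $d2^dn^2$. Given any rank method $L$, take the weight vector of Proposition~\ref{prop:weights} and the tree of Corollary~\ref{cor:cost}. By \eqref{eq:size}, every outcome of the random formula lies in $\mathcal C$. One of these outcomes has rank at least $R(L)/K$.

Lemma~\ref{la:amplify} therefore applies to $\mathcal C$. It gives a polynomial of rank at least $R(L)/3$ with a formula of size at most $K\cdot d2^dn^2\le n^2\Lambda^{6d}$.
\end{proof}

\section{A rank method that attains the exponent \texorpdfstring{$2$}{2}}\label{sec:sharp}

In this section the field is arbitrary. We use a partial derivative matrix with slightly more column blocks than row blocks.

\begin{sharprest}
For $n=p^q$ and $d=2q-1$, there is a nonzero rank method $L$ on $\mathcal T_{n,d}$ such that $\rank\,L(g)\le s\cdot R(L)/n^{2-2/q}$ whenever $g$ has a set-multilinear formula of size $s$.
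\end{sharprest}

\begin{proof}
Put $D:=p^{q-1}=n^{1-1/q}$. Call $q-1$ of the blocks \emph{row blocks} and the other $q$ \emph{column blocks}. In each column block, set all but the first $D$ variables to zero.

If $g$ is set-multilinear in $a$ row blocks and $b$ column blocks, let $L(g)$ be its $n^a\times D^b$ coefficient matrix. Products of polynomials become Kronecker products, so rank is multiplicative. On $\mathcal T_{n,d}$ the matrix is square, and $R(L)=D^q$.

We prove two bounds by induction on a formula of size $s$ for $g$:
\begin{enumerate}
\item[(i)] if $b\ge1$, then $\rank\,L(g)\le sD^{b-1}$;
\item[(ii)] if $b\ge2$ and $b>a$, then $\rank\,L(g)\le sD^{b-2}$.
\end{enumerate}
For a single variable, (i) is clear and (ii) is vacuous. Both bounds are preserved by linear combinations. So let $g=g_1g_2$, where $g_i$ has $a_i$ row blocks and $b_i$ column blocks. We always have $\rank\,L(g_i)\le D^{b_i}$.

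For (i), one factor has a column block. Apply (i) to that factor and the trivial bound to the other.

For (ii), we may assume $b_1>a_1$. If $b_1\ge2$, apply (ii) to $g_1$ and the trivial bound to $g_2$. Otherwise $b_1=1$ and $a_1=0$, so $L(g_1)$ has a single row. Then $b_2=b-1\ge1$, and (i) applied to $g_2$ gives $\rank\,L(g)\le sD^{b-2}$.

At the output, $b=q>a$. So (ii) gives $\rank\,L(g)\le sR(L)/D^2$.
\end{proof}

In particular, the polynomial whose coefficient matrix is the identity needs set-multilinear formulas of size at least $n^{2-2/q}$. As $q$ grows, this exponent tends to the limit imposed by Theorem~\ref{thm:main}.

\end{document}
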